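\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\def\R{\mathbb R}
\def\H{\mathbb H}
\def\U{\mathbb U}
\def\M{\mathbf M}
\def\tf{\mathring{A}}
\def\ur{\underline r}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\title[Constant mean curvature foliations]{Existence and uniqueness of constant mean curvature foliations of asymptotically hyperbolic manifolds: optimal decay and no pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an asymptotically hyperbolic manifold of dimension $n+1\geq3$ with future timelike mass vector is foliated near infinity by stable spheres with constant mean curvature, and that every closed stable constant mean curvature hypersurface enclosing a fixed large ball is a leaf. No assumption is made on the topology, outer radius or Hawking mass of the hypersurface. The metric may decay at any rate larger than $(n+1)/2$, which is optimal. The proof combines balanced test functions with the divergence structure of the mass integrand.
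\end{abstract}

\maketitle

\section{Introduction}

Following work of Huisken and Yau \cite{HY} in the asymptotically flat case, Rigger \cite{Rigger} and Neves and Tian \cite{NT1} studied foliations by stable spheres with constant mean curvature in $3$-manifolds asymptotic to Anti-de Sitter-Schwarzschild space. In \cite{NT2}, Neves and Tian treated all asymptotically hyperbolic $3$-manifolds whose mass term has positive trace. They proved uniqueness among spheres whose outer and inner radii satisfy the pinching condition $\overline r-\ur\leq C$.

This theorem has since been extended in two directions. Nerz \cite{Nerz} assumed only that the mass vector is timelike and that the metric decays at a rate $\tau>5/2$. His uniqueness statement concerns spheres with $\overline r\leq\zeta\ur$ for a suitable $\zeta<7/6$, and he pointed out the gap between $5/2$ and the rate $3/2$ above which the mass is defined. Chodosh, Eichmair, Shi, and Zhu \cite{CESZ} replaced pinching by a bound on the Hawking mass, for spheres in manifolds asymptotic to Anti-de Sitter-Schwarzschild space. In higher dimensions, Mazzeo and Pacard \cite{MP} constructed foliations of conformally compact manifolds under a nondegeneracy condition, which fails when the conformal infinity is the round sphere.

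The purpose of this paper is to prove existence and uniqueness in every dimension and in the whole range of decay rates in which the mass is defined. The only restriction on the competing stable hypersurfaces is that they enclose a large ball. This is a hyperbolic counterpart of the theorem of Qing and Tian \cite{QT}. Already in dimension three it lowers $5/2$ to $3/2$, removes the pinching and Hawking mass conditions, and allows any genus.

There are two main ingredients. First, the errors in the mean curvature and in the normal Ricci curvature of a hypersurface are tangential divergences, up to much smaller terms, with constants that do not depend on the center of the polar coordinates. We obtain this from an identity of Jang and Miao \cite{JM} and from the description of the mass by the Einstein tensor \cite{Herzlich}. Second, we insert balanced test functions in the stability inequality, in the manner of Hersch \cite{Hersch}, Christodoulou and Yau \cite{CY}, and El Soufi and Ilias \cite{EI}. Together these show that a stable hypersurface is close to a geodesic sphere, however far its center may be from the origin. The mass integrals then locate the center. The proof ends with the continuity method of \cite{Metzger,NT2}.

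We do not treat null or spacelike mass vectors. Nor do we recover the results of \cite{Nerz} on unstable spheres, or the rates of convergence available under stronger decay.

Section \ref{sec2} states the theorem and shows that its hypotheses are sharp. Section \ref{prelim} derives the divergence structure, and Section \ref{int} exploits stability. In Section \ref{ap} we compare the hypersurface with a geodesic sphere, and in Section \ref{unique} we find its center. Section \ref{ex} proves existence and uniqueness.

\section{Definitions and statement of main theorem}\label{sec2}

\subsection{Definitions}
Let $n\geq2$ and let $(\H,b)$ be hyperbolic space of dimension $n+1$, with connection $\bar\nabla$. We write $r$ for the distance to an origin $o$, and $B_t=\{r<t\}$. The round metric of $S^n$ is $g_0$, with connection $\nabla_0$, measure $d\mu_0$, and volume $\omega_n$.

\begin{defi}
A smooth Riemannian manifold $(M^{n+1},g)$ is asymptotically hyperbolic of order $\tau$ if the complement of a compact set is identified with $\{r>r_1\}\subset\H$ in such a way that $h=g-b$ satisfies
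$$|h|+|\bar\nabla h|+|\bar\nabla^2h|\leq Ce^{-\tau r}.$$
It satisfies hypothesis (H) if, in addition, with $R$ the scalar curvature of $g$,
$$\tau>\frac{n+1}2,\qquad e^r\big(R+n(n+1)\big)\in L^1,\qquad R+n(n+1)=o(e^{-(n+1)r}).$$
\end{defi}

A static potential is a function $W$ on $\H$ with $\bar\nabla^2W=Wb$. Set
$$\U_W=W(\dv h-d\tr h)+(\tr h)\,dW-h(\bar\nabla W,\cdot).$$
Then $\dv\U_W=W\varrho$, where $\varrho=R+n(n+1)+O(e^{-2\tau r})$ is the linearization of the scalar curvature at $b$ in the direction $h$. Under (H) the mass vector
$$\M(W)=\lim_{t\to\infty}\int_{\partial B_t}\U_W(\partial_r)$$
of Chru\'sciel and Herzlich \cite{CH} therefore exists. It is timelike if the origin can be chosen so that
\begin{equation}\label{centered}
\M(W)=2n\omega_n\,m\,W(o)\quad\mbox{for all }W,\quad\mbox{with } m\neq0.
\end{equation}
We always make this choice; $o$ is the center of mass of \cite{CCS}. The vector is future pointing if $m>0$.

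By a hypersurface $\Sigma$ we mean a closed, connected, embedded one in $\{r>r_1\}$. It bounds a compact domain $\Omega\subset\H$, and we use the outward normal. We say that $\Sigma$ encloses $B_t$ if $B_t\subset\Omega$, and we put $\ur=\min_\Sigma r$ and $\overline r=\max_\Sigma r$. A hypersurface with constant mean curvature in $(M,g)$ is stable if
$$Q(f,f)=\int_\Sigma\big(|df|_g^2-qf^2\big)d\mu_g\geq0,\qquad q=|A_g|^2+Rc(\nu_g,\nu_g),$$
whenever $\int_\Sigma f\,d\mu_g=0$. It is strictly stable if equality forces $f=0$.

\subsection{Statement of main result}

\begin{thm}\label{main}
Let $(M^{n+1},g)$, $n\geq2$, satisfy hypothesis (H) and have timelike mass vector. If $m>0$, there are $\rho_0$ and $r_0$ for which the following hold.
\begin{itemize}
\item[(i)] The complement of a compact set is smoothly foliated by strictly stable spheres $\Sigma_\rho$, $\rho>\rho_0$, with constant mean curvature $n\coth\rho$.
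\item[(ii)] Every stable constant mean curvature hypersurface that encloses $B_{r_0}$ is one of the $\Sigma_\rho$.
\item[(iii)] Each $\Sigma_\rho$ is a radial graph. As $\rho\to\infty$ we have $\sup_{\Sigma_\rho}(|r-\rho|+|\partial_r^\top|)\to0$ and
$$|\Sigma_\rho|_g=\omega_n\sinh^n\rho-(n\omega_nm+o(1))\sinh\rho.$$
\end{itemize}
If $m<0$, there is $r_0$ such that no stable constant mean curvature hypersurface encloses $B_{r_0}$.
\end{thm}

The metrics of \cite{NT2} have $n=2$, $\tau=3$, $R+6=O(e^{-4r})$, and $m>0$, so they are covered.

\subsection{Sharpness}
(a) \emph{The theorem fails for $\tau=(n+1)/2$.} As observed in \cite{CH}, writing the hyperbolic metric as $d\tilde r^2+\sinh^2\tilde r\,g_0$ with $\tilde r=r+e^{-\tau r}$ produces a nonzero mass vector; here $2m=\tau(\tau+4)2^{-n-1}>0$. All other hypotheses hold, but uniqueness fails in hyperbolic space.

(b) \emph{In (H), $o$ cannot be replaced by $O$.} With $a=\sinh r$, let
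\begin{equation}\label{ads}
g=\frac{da^2}{1+a^2-2\mathsf m(r)a^{1-n}}+a^2g_0 .
\end{equation}
Then $R+n(n+1)=2n\mathsf m'/(a^n\cosh r)$. The Jacobi operator of a coordinate sphere acts on first spherical harmonics as multiplication by
$$na^{-n-1}\big((n+1)\mathsf m-\mathsf m'\tanh r\big).$$
Take $1\leq\mathsf m\leq2$, with $\mathsf m'$ a sum of bumps of height $4(n+1)$ and width $j^{-2}$ at the large integers $j$. This metric has every order $\tau<n+1$ and satisfies the modified hypothesis. If the theorem held, the leaves would be rotationally invariant by (ii), hence coordinate spheres. But arbitrarily large coordinate spheres are unstable.

(c) \emph{Enclosing $B_{r_0}$ cannot be replaced by having large area.} Take $g=dr^2+(\sinh^2r+f\sinh^{1-n}r)g_0$, where $0\leq f\in C^\infty(S^n)$ is nonzero and supported in a hemisphere. Then (H) holds with $m>0$, and the region where $g=b$ contains arbitrarily large geodesic spheres.

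\section{Preliminaries}\label{prelim}

From now on we assume (H) and \eqref{centered}. Decreasing $\tau$, we suppose $\tau<n$, and we fix $\sigma$ with
$$\max\{n,\tau+1\}<\sigma<n+1.$$
After multiplication by a cutoff function, $h$ is defined on all of $\H$.

Let $g^0$ be the Anti-de Sitter-Schwarzschild metric, that is, \eqref{ads} with $\mathsf m\equiv m$, and let $g^t=(1-t)g^0+tg$. Since $\varrho$ and $\M$ are linear in $h$, the metrics $g^t$, $0\leq t\leq1$, satisfy (H) uniformly and have the same mass vector.

Until the end of Proposition \ref{jacobi} we consider a \emph{sequence} of hypersurfaces enclosing $B_{r_1}$ with $\ur\to\infty$. Each is stable with constant mean curvature $n\kappa$ for one of the metrics $g^t$, which we call $g$. We omit the index and discard finitely many terms when needed. Limits refer to the sequence, and constants $C$ do not depend on the index. We set
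$$\lambda=e^{\ur},\qquad \eps=\lambda^{n/2-\tau}.$$
The condition $\tau>(n+1)/2$ says that $\ur\,\eps^2=o(\lambda^{-1})$.

Unmarked quantities refer to the hyperbolic metric. Thus $\nu$, $\gamma$, $\nabla$, $d\mu$, $A$, $H$ are the normal, metric, connection, measure, second fundamental form, and mean curvature of $\Sigma$ in $\H$. Unmarked integrals and the norms $\|\cdot\|_k$ of $L^k$ are taken over $(\Sigma,d\mu)$. We put $E=Rc(\nu_g,\nu_g)+n$, so that
$$q=|\tf_g|^2+n(\kappa^2-1)+E,\qquad E=O(e^{-\tau r}).$$
Comparison with coordinate spheres at the farthest and nearest points gives
\begin{equation}\label{kappa}
1-Ce^{-\tau\overline r}\leq\kappa\leq1+o(1).
\end{equation}

Given a base point $p\in\H$, let $(s,\theta)$ be polar coordinates about $p$, and set
$$c=\coth s,\qquad V=\cosh s,\qquad \nu_s=\langle\nu,\partial_s\rangle.$$
All estimates in this section are uniform in $p$. We have
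\begin{equation}\label{hess}
\nabla^2s=c(\gamma-ds\otimes ds)-\nu_sA,\qquad \nabla\nu_s=(A-c\nu_s)\nabla s,
\end{equation}
and hence
\begin{equation}\label{laplace}
-\Delta s=n(\kappa-c)+(H-n\kappa)-N,\qquad N=H(1-\nu_s)-c|\nabla s|^2.
\end{equation}
If $\nu_s>0$ on $\Sigma$, each ray from $p$ meets $\Sigma$ at most once, and $\theta:\Sigma\to S^n$ is a diffeomorphism. We then identify $\Sigma$ with $S^n$, and
\begin{equation}\label{graph}
d\mu=\frac{\sinh^ns}{\nu_s}\,d\mu_0,\qquad
\langle\nabla s,\nabla\phi\rangle=\frac{\nu_s^2}{\sinh^2s}\langle\nabla_0s,\nabla_0\phi\rangle .
\end{equation}
The deviation of $\Sigma$ from a sphere about $p$ is measured by
$$D=|A-\kappa\gamma|+|\kappa\nu-c\,\partial_s|.$$
Since
$$|\kappa\nu-c\partial_s|^2=(\kappa-c\nu_s)^2+c^2|\nabla s|^2=(\kappa-c)^2+2\kappa c(1-\nu_s),$$
we have
$$|\kappa-c|+c|\nabla s|+c(1-\nu_s)\leq CD,\qquad 1-\nu_s\leq D^2,\qquad |A|+c\leq C(1+D).$$

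\begin{lemm}\label{area}
For each $\beta>n$ we have $\int e^{-\beta r}\nu_s\leq C\lambda^{n-\beta}$.
\end{lemm}
\begin{proof}
Apply the divergence theorem on $\H\setminus\Omega\subset\{r\geq\ur\}$ to the field $e^{-\beta r}\partial_s$, whose divergence is at least $-\beta e^{-\beta r}$.
\end{proof}

In particular, if $\nu_s\geq1/2$ for some base point, then
\begin{equation}\label{weights}
\int e^{-\beta r}\leq C\lambda^{n-\beta}\quad\mbox{for }\beta>n,\qquad\|e^{-\tau r}\|_2\leq C\eps.
\end{equation}

\begin{lemm}\label{poincare}
Let $Z$ be a smooth vector field on $\H$ with $|Z|\leq CVe^{-\tau r}$ and $|\dv Z|\leq CVe^{-\sigma r}$. There is a smooth tangent field $Y$ on $\Sigma$ with
$$\langle Z,\nu\rangle=\dv_\Sigma Y+O(Ve^{-\sigma r}),\qquad |Y|\leq CVe^{-\tau r}.$$
\end{lemm}
\begin{proof}
Let $\alpha$ be the $n$-form dual to $Z$. Write $\alpha=dK\alpha+Kd\alpha$, where $K$ is the radial homotopy operator centered at $p$. For a $k$-form $\beta$,
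$$|K\beta|(s,\theta)\leq\int_0^s\Big(\frac{\sinh t}{\sinh s}\Big)^{k-1}|\beta|(t,\theta)\,dt .$$
For $t\leq s$ we have $\sinh t\leq e^{t-s}\sinh s$, $\cosh t\leq2e^{t-s}\cosh s$, and $r(t,\theta)\geq r(s,\theta)-(s-t)$. Therefore
\begin{align*}
|K\alpha|&\leq CVe^{-\tau r}\int_0^se^{-(n-\tau)(s-t)}dt,\\
|Kd\alpha|&\leq CVe^{-\sigma r}\int_0^se^{-(n+1-\sigma)(s-t)}dt .
\end{align*}
Both integrals are bounded. Restrict to $\Sigma$ and let $Y$ be dual to $K\alpha$.
\end{proof}

Let $h_\nu$ be the tangential part of $h(\nu,\cdot)$. The linearization of the mean curvature at $b$ in the direction $h$ is given by
$$2\dot H=(d\tr h-\dv h)(\nu)-\dv_\Sigma h_\nu-\langle A,h\rangle .$$
The second fundamental form depends affinely on $A$ when the ambient metric changes. Hence $n\kappa=H+\dot H+O((1+|A|)e^{-2\tau r})$ and
\begin{equation}\label{compare}
|H-n\kappa|+|A-\kappa\gamma-\tf_g|\leq C(1+|A|)e^{-\tau r}.
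\end{equation}
Substituting $\dot H$ in the definition of $\U_W$ gives, as in \cite{JM},
\begin{multline}\label{JM}
\U_W(\nu)=2W(H-n\kappa)-\dv_\Sigma(Wh_\nu)-\langle WA-\nu(W)\gamma,h\rangle\\
+O\big(|W|(1+|A|)e^{-2\tau r}\big).
\end{multline}

We call a function on $\Sigma$ \emph{negligible} if it has the form
$$\dv_\Sigma Y+O(e^{-\tau r}D+e^{-\sigma r})\quad\mbox{with}\quad|Y|\leq Ce^{-\tau r}.$$

\begin{prop}\label{negl}
The functions $E\tanh s$ and
$$\Phi=2(n\kappa-H)+\frac{\tr_\Sigma h}{\sinh s\cosh s}$$
are negligible. Moreover,
\begin{equation}\label{Phi}
\Phi=-V^{-1}\U_V(\nu)-\dv_\Sigma h_\nu+O(e^{-\tau r}D+e^{-2\tau r}).
\end{equation}
\end{prop}
\begin{proof}
We have $A-V^{-1}\nu(V)\gamma=(c-\tanh s)\gamma+O(D)$ and $|\nabla V|\leq CVD$. So \eqref{Phi} follows from \eqref{JM} with $W=V$. For $Z$ as in Lemma \ref{poincare}, the function $V^{-1}\langle Z,\nu\rangle$ is negligible. This applies to $Z=\U_V$, since $\varrho=O(e^{-(n+1)r})$.

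Next let $\dot G$ be the linearization at $b$, in the direction $h$, of $Rc-\frac12Rg-\frac{n(n-1)}2g$. Then $\dv\dot G=0$ and $\tr\dot G=\frac{1-n}2\varrho$. Hence $Z=\dot G(\bar\nabla V,\cdot)$ has divergence $\frac{1-n}2V\varrho$, and Lemma \ref{poincare} applies. Finally,
$$V^{-1}\langle Z,\nu\rangle=\tanh s\;\dot G(\partial_s,\nu)=E\tanh s+O(e^{-\tau r}D+e^{-(n+1)r}).\qedhere$$
\end{proof}

We shall also use the following standard compactness. The mean curvature equation of $g$ has uniformly Lipschitz coefficients. So a bound for $|A|$ yields uniform local $C^{2,\alpha}$ bounds, and pointed limits exist in $C^2$ as complete two-sided immersions in $\H$. If instead $\sup|A|$ is unbounded, rescaling at maximum points yields a complete nonflat minimal immersion in $\R^{n+1}$. In both cases the limit is stable with respect to compactly supported functions of mean zero.

\section{Integral estimates}\label{int}

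From now on, unless we say otherwise, $p$ is a minimum point of the proper $C^1$ function $p\mapsto\int_\Sigma\operatorname{dist}_b(p,x)\,d\mu_g(x)$. Then
\begin{equation}\label{balance}
\int_\Sigma\theta^i\,d\mu_g=0,\qquad i=1,\dots,n+1,
\end{equation}
so the $\theta^i$ are admissible in the stability inequality. We write $|d\theta|^2=\sum_i|d\theta^i|^2$.

\subsection{The case $n\geq3$}

\begin{prop}\label{hersch}
If $n\geq3$, then $\int D^2\to0$.
\end{prop}
\begin{proof}
We do not yet know that $p\notin\Sigma$. This causes no difficulty: $c^2$ is integrable, $\theta^i\in H^1$, and the boundary terms at $p$ in the integrations by parts below vanish. Put
$$\mathcal E=\int(1+D)(e^{-\tau r}D+e^{-\sigma r}).$$
Since $\sum_id\theta^i\otimes d\theta^i=(c^2-1)(b-ds\otimes ds)$, we have $|d\theta|^2=(c^2-1)(n-|\nabla s|^2)$ and
\begin{align*}
\int|d\theta|_g^2\,d\mu_g&=\int\Big(|d\theta|^2+\frac{n-2}2(c^2-1)\tr_\Sigma h\Big)+O(\mathcal E),\\
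\int n(\kappa^2-1)\,d\mu_g&=\int\Big(n(\kappa^2-1)+\frac n2(c^2-1)\tr_\Sigma h\Big)+O(\mathcal E).
\end{align*}
Thus $\sum_iQ(\theta^i,\theta^i)\geq0$ reads
\begin{equation}\label{h1}
\int|\tf_g|^2d\mu_g+\int\Big(n(\kappa^2-1)-|d\theta|^2+(c^2-1)\tr_\Sigma h+E\Big)\leq C\mathcal E .
\end{equation}
The first variation formula for the field $c\,\partial_s$ is
$$\int\big(nc^2-(2c^2-1)|\nabla s|^2\big)=\int Hc\,\nu_s .$$
Expanding the square below and using $\nu_s^2=1-|\nabla s|^2$, we obtain
\begin{multline*}
\int\big(n(\kappa^2-1)-|d\theta|^2\big)\\
=\int\Big(n(\kappa-c\nu_s)^2+\big(1+(n-3)c^2\big)|\nabla s|^2+2c\nu_s(n\kappa-H)\Big).
\end{multline*}
By \eqref{compare}, dropping the factor $\nu_s$ in the last term costs $O(\mathcal E)$. The terms of \eqref{h1} which have no sign then add up to $\int c\,(\Phi+E\tanh s)$. This is $O(\mathcal E)$ by Proposition \ref{negl}, because $|\nabla c|\leq c^2|\nabla s|\leq C(1+D)D$. Using \eqref{compare} once more,
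$$I:=\int\Big(|A-\kappa\gamma|^2+(\kappa-c\nu_s)^2+|\nabla s|^2\Big)\leq C\mathcal E .$$

We claim that $\int D^2\leq CI$. Only $\int_{\{s\leq1\}}c^2$ needs an estimate. Since $\kappa\to1<\coth2$, the integrand of $I$ has a positive lower bound on $\{s\leq2\}$. Also $\dv_\Sigma(c\partial_s)\geq(n-2)c^2$. The first variation formula for a cutoff of $c\partial_s$ therefore gives
$$\int_{\{s\leq1\}}c^2\leq C\int_{\{s\leq2\}}(1+H^2)\leq CI,$$
which proves the claim. Hence $\int D^2\leq C\mathcal E$. Since $2\tau>\sigma$, absorbing terms yields $\int D^2\leq C\int e^{-\sigma r}$. Finally $1\leq\nu_s+D^2$, so by Lemma \ref{area}
$$\int e^{-\sigma r}\leq C\lambda^{n-\sigma}+\lambda^{-\sigma}\int D^2 .$$
It follows that $\int D^2\leq C\lambda^{n-\sigma}$.
\end{proof}

\begin{prop}\label{round}
If $n\geq3$, then $\sup D\to0$ and $\min s\to\infty$, and there are constants $\rho'$ with $\sup|s-\rho'|\to0$.
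\end{prop}
\begin{proof}
The area of $\Sigma\cap\{s\leq2\}$ tends to zero. By the monotonicity formula in the metric $g$, we have $s\geq1$ on $\Sigma$. Let $B$ be a hyperbolic ball of radius $t\leq1/2$ centered on $\Sigma$. The divergence theorem for $\partial_s$ on $\Omega\cap B$ bounds $\int_{\Sigma\cap B}\nu_s$ by $Ct^{n+1}$ plus the integral over $\partial B$ of the inward part of the normal component of $\partial_s$. Hence
$$|\Sigma\cap B|\leq\int_{\Sigma\cap B}\nu_s+\int D^2\leq(1+Ct)\,v_nt^n+o(1),$$
where $v_n$ is the volume of the unit ball in $\R^n$.

We now argue as in \cite{White}. If $|A|$ were unbounded, monotonicity and the last estimate, with $t$ arbitrarily small, would show that the nonflat minimal limit has all area ratios at most one. It would then be a hyperplane, a contradiction. So $|A|$ is bounded and $D$ is uniformly H\"older continuous. Proposition \ref{hersch} gives $\sup D\to0$. In particular $\min s\to\infty$ and $\nu_s\to1$ uniformly.

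Let $w=e^{(n-2)s/2}$, and let $e^{(n-2)\rho'/2}$ be its mean over $S^n$. By \eqref{graph}, $\int_{S^n}|\nabla_0w|^2\leq C\int|\nabla s|^2\to0$. The Sobolev--Poincar\'e inequality on $S^n$ gives
$$\int\big|1-e^{(n-2)(\rho'-s)/2}\big|^{2n/(n-2)}\to0 .$$
Since $s$ is $1$-Lipschitz and $|A|$ is bounded, $s-\rho'\to0$ uniformly.
\end{proof}

\subsection{The case $n=2$}
Here $3/2<\tau<2$ and $\eps=\lambda^{1-\tau}$. We use the theorem of da Silveira \cite{daS}: \emph{let a complete noncompact immersed surface with constant mean curvature be stable with respect to compactly supported functions of mean zero. In $\R^3$ it is a plane. In $\H^3$, if $H\geq2$, it is a horosphere.}

Apply this to the limits described at the end of Section \ref{prelim}; compare \cite{EM}. They have $H=0$ in $\R^3$ or $H=2$ in $\H^3$, and so are noncompact. We conclude that
\begin{equation}\label{umbilic}
\sup|A-\gamma|\to0 .
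\end{equation}
So $\Omega$ is convex, and $\nu_s>0$ for every base point in its interior. By \eqref{hess}, at a minimum of $\nu_s$ either $\nu_s=1$ or $c\nu_s$ is a principal curvature. Therefore
\begin{equation}\label{angle}
\min\nu_s\geq(1-o(1))\tanh(\min s).
\end{equation}
Taking $o$ as base point, we see that $\nu_r\to1$ uniformly and that \eqref{weights} holds. Define
$$\|f\|_*=\sup\Big\{\int f\phi\ :\ \|\nabla\phi\|_2+\|\phi\|_\infty\leq1\Big\}\leq\|f\|_1 .$$

\begin{prop}\label{mink}
If $n=2$, then $\kappa>1$, $(\kappa-1)|\Sigma|\to2\pi$, and
$$\|A-\gamma\|_2+\|H-2\kappa\|_*+\|E\|_*\leq C\eps .$$
\end{prop}
\begin{proof}
In this proof the base point is $o$. Let $a=\tau-1$ and
$$J=\int e^{-ar}\big(|\nabla r|^2+|\kappa-1|\big).$$
We have $N=(1-\nu_r)(H-c(1+\nu_r))=o(1)|\nabla r|^2$. Testing \eqref{laplace} with $e^{-ar}$ gives
\begin{equation}\label{J}
\int e^{-ar}\big((a-o(1))|\nabla r|^2+2(\kappa-1)\big)\leq C\eps+\int e^{-ar}(2\kappa-H).
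\end{equation}
By \eqref{kappa}, \eqref{compare}, and \eqref{weights}, this implies $J\leq C\lambda\eps^2\to0$.

The equations $\nabla^2V=V\gamma-\nu(V)A$ and $2\dv\tf=dH$ give Minkowski's identity
$$2\int\nu(V)|\tf|^2=\int(2\kappa-H)\Delta V .$$
Here $|\Delta V|\leq CV(|\kappa-1|+|\nabla r|^2+e^{-\tau r})$. Hence $\int V|\tf|^2\leq C(J+\lambda\eps^2)$, and so $\|\tf\|_2\leq C\eps$. Since $D\leq C(|\tf|+|\kappa-1|+|\nabla r|+e^{-\tau r})$, the Cauchy--Schwarz inequality yields
$$\int e^{-\tau r}D\leq C\big(\eps^2+(\eps J)^{1/2}\big).$$
Proposition \ref{negl} now shows that
\begin{equation}\label{star}
\|H-2\kappa\|_*+\|E\|_*\leq C\big(\eps+(\eps J)^{1/2}\big)\to0 .
\end{equation}
The Gauss--Bonnet formula reads
\begin{equation}\label{GB}
\int\Big(H-2+\frac{(H-2)^2}4\Big)=4\pi+\frac12\int|\tf|^2 .
\end{equation}
If $\kappa\leq1$, then $|H-2|\leq Ce^{-\tau r}$ by \eqref{kappa}, and the left side is at most $o(1)$. So $\kappa>1$, and \eqref{GB} gives $(\kappa-1)|\Sigma|\to2\pi$. As $|\Sigma|\geq\lambda^2/C$, we get $\|\kappa-1\|_2\leq C\eps$, and then $\|A-\gamma\|_2\leq C\eps$.

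Since $\kappa>1$, \eqref{J} and \eqref{star} give $J\leq C\eps+o(1)\big(\eps+(\eps J)^{1/2}\big)$. Thus $J\leq C\eps$, and \eqref{star} finishes the proof.
\end{proof}

We return to the base point satisfying \eqref{balance}. The last step of the next proof uses the near equality in Hersch's inequality, in the spirit of \cite{KNPS}.

\begin{prop}\label{small}
If $n=2$, then $\min s\to\infty$, $\sup D\to0$, $\|\Delta s\|_*\to0$, and
\begin{equation}\label{quartic}
\|1-\nu_s\|_2^2+\|c-1\|_2^2+\|N\|_1\leq C\eps^2+C\int_{S^2}e^{-2s}d\mu_0 .
\end{equation}
\end{prop}
\begin{proof}
By convexity and \eqref{balance}, $p\in\Omega$. Suppose that $\min s$ is bounded along a subsequence, and move $p$ to a fixed point by isometries. By \eqref{umbilic}, the convex sets $\Omega$ subconverge to a horoball. This horoball contains exactly one ray from $p$; let $\xi$ be its direction. By convexity, $\theta(x)\to\xi$ whenever $x\in\Sigma$ and $s(x)\to\infty$. Also $|\Sigma\cap\{s\leq L\}|\leq4\pi\sinh^2L$ for each $L$, while $|\Sigma|\to\infty$. So the mean of $\theta$ tends to $\xi$, contradicting \eqref{balance}. Hence $\min s\to\infty$, and $\sup D\to0$ by \eqref{umbilic} and \eqref{angle}.

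Integrate $\Delta s=c(1-\nu_s)^2+(2c-H)\nu_s$. Since $2(c-1)\nu_s\,d\mu=(1-e^{-2s})d\mu_0$, we obtain
$$\int c(1-\nu_s)^2=\int(H-2)-4\pi-\int(H-2)(1-\nu_s)+\int_{S^2}e^{-2s}d\mu_0 .$$
By \eqref{GB} and Proposition \ref{mink}, this proves the bound for $1-\nu_s$. The bound for $c-1$ follows from \eqref{graph}, and that for $N$ from $N=(1-\nu_s)(H-c(1+\nu_s))$.

By Proposition \ref{mink} and \eqref{graph},
$$q\,d\mu_g=(4(\kappa-1)+f_1)\,d\mu,\qquad |d\theta|_g^2\,d\mu_g=(4(c-1)+f_2)\,d\mu,$$
with $\|f_1\|_*+\|f_2\|_1\to0$. Both measures have total mass $8\pi+o(1)$. Hence $\sum_iQ(\theta^i,\theta^i)\to0$, and by stability each term tends to zero. By \eqref{balance}, we also have $Q(\theta^i,1)=-\int(|\tf_g|^2+E)\theta^i\,d\mu_g\to0$.

Let $\|\nabla\phi\|_2+\|\phi\|_\infty\leq1$, and let $\phi_i$ be $\phi\theta^i$ minus its mean with respect to $d\mu_g$. Then $Q(\phi_i,\phi_i)\leq C$. The Cauchy--Schwarz inequality for $Q$ on functions of mean zero gives $Q(\theta^i,\phi_i)\to0$, uniformly in $\phi$. Therefore
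$$4\int\phi(c-\kappa)+o(1)=\int\phi\big(|d\theta|_g^2-q\big)d\mu_g=\sum_iQ(\theta^i,\phi\theta^i)\to0 .$$
So $\|\kappa-c\|_*\to0$, and \eqref{laplace} gives $\|\Delta s\|_*\to0$.
\end{proof}

The next lemma is a standard truncation argument; compare \cite{BG}.

\begin{lemm}\label{trunc}
Let $n=2$, and identify $\Sigma$ with $S^2$ by radial projection from either $o$ or $p$. If $\|\Delta f\|_*\leq\delta$ and $f_0$ is a median of $f$ for $d\mu_0$, then
$$\int_{S^2}\exp\Big(\frac{|f-f_0|}{C\delta}\Big)d\mu_0\leq C,\qquad\int_{S^2}|\nabla_0f|\,d\mu_0\leq C\delta .$$
\end{lemm}
\begin{proof}
The Dirichlet integrals of $\gamma$ and $g_0$ are uniformly comparable. We may take $\delta=1$ and $f_0=0$. For $L\geq1$ and $j\geq0$, let $\phi=\min\{(f-jL)_+,L\}$ and $a_j=\mu_0(\{f>jL\})$. Then $\|\nabla\phi\|_2^2=\int\langle\nabla f,\nabla\phi\rangle\leq\|\nabla\phi\|_2+L$, so $\|\nabla\phi\|_2^2\leq CL$. As $\phi$ vanishes on half of the sphere, Sobolev's inequality gives
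$$L^2a_{j+1}\leq\int_{S^2}\phi^2\leq C\Big(\int_{S^2}|\nabla_0\phi|\Big)^2\leq CLa_j .$$
For a fixed large $L$ we get $a_{j+1}\leq a_j/2$. Summing over $j$, and doing the same for $-f$, proves both estimates.
\end{proof}

\section{Approximation to coordinate spheres}\label{ap}

In every dimension we now know that $\Sigma$ is a radial graph about $p$, that $\min s\to\infty$ and $\sup D\to0$, and that \eqref{weights} holds. We make this quantitative, still without any bound for $r(p)$.

\begin{thm}\label{approx}
We have $\kappa=\coth\rho$ for some $\rho$. Set $\ell=\sinh\rho$ and $u=s-\rho$.
\begin{itemize}
\item[(i)] For all $\phi\in C^1(S^n)$,
$$\ell^{n-2}\int_{S^n}\big(\langle\nabla_0u,\nabla_0\phi\rangle-nu\phi\big)d\mu_0=\int(H-n\kappa)\phi+O(\eps^2\|\phi\|_{C^1}).$$
\item[(ii)] There is a constant $s_0$ with $1\leq s_0\leq r(p)+\ur+1$ and
$$\int\big(e^{-\tau r}D+e^{-\sigma r}|e^{s-s_0}-1|\big)\leq C\eps^2 .$$
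\item[(iii)] If $r(p)$ is bounded, then $\sup|u|+|s_0-\rho|\to0$ and
$$\int D^2+\ell^{n-2}\|u\|^2_{H^1(S^n)}=o(\lambda^{-1}).$$
\end{itemize}
\end{thm}

\begin{proof}[Proof for $n\geq3$]
Let $\rho'$ be as in Proposition \ref{round}, and let $\ell'=\sinh\rho'$. Then $\gamma=(1+o(1))\ell'^2g_0$. So the norm $\|\phi\|_\sharp=\ell'^{(n-2)/2}\|\phi\|_{H^1(S^n)}$ controls $\|\nabla\phi\|_2$, $\ell'^{-1}\|\phi\|_2$, and $\|\phi\|_{2n/(n-2)}$. By \eqref{weights} and Proposition \ref{hersch},
$$\|e^{-\sigma r}\|_{\frac{2n}{n+2}}\leq C\lambda^{\frac{n+2}2-\sigma}\leq C\eps,\qquad
\|e^{-\tau r}D\|_{\frac{2n}{n+2}}\leq\|e^{-\tau r}\|_n\|D\|_2\leq C\eps .$$
Proposition \ref{negl} therefore gives
\begin{equation}\label{dual}
\Big|\int(H-n\kappa)\phi\Big|\leq C\eps\|\phi\|_\sharp .
\end{equation}
Also $|N|\leq C|\nabla s|^2$. Integrating \eqref{laplace}, we find $\int(\kappa-c)=o(\ell'^{n-2})$, that is, $\kappa=\coth\rho'+o(\ell'^{-2})$. Hence $\kappa=\coth\rho$ with $\rho-\rho'\to0$. So $u\to0$ uniformly and in $H^1(S^n)$.

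We have $\kappa-c=\ell^{-2}(u+O(u^2))$ and $1-\nu_s\leq|\nabla s|\leq C|\nabla_0u|$. Test \eqref{laplace} with $\phi$ and use \eqref{graph}. This gives the identity in (i), with an error bounded by
$$C\ell^{n-2}\int_{S^n}\Big((|u|+1-\nu_s)\big(|\nabla_0u||\nabla_0\phi|+|u||\phi|\big)+|\nabla_0u|^2|\phi|\Big)d\mu_0.$$
The error is $O(\|u\|_\sharp^2\|\phi\|_{C^1})$ in general, and $o(\|u\|_\sharp^2)$ for $\phi=u$.

Put $\bar\eps=\ell^{1-n/2}\eps$. The choice $\phi=1$, together with \eqref{dual}, bounds $\int_{S^n}u$ by $C(\bar\eps+\|u\|_{H^1}^2)$. Expanding $d\mu_g$ in \eqref{balance} gives the same bound for $\int_{S^n}u\theta^i$, because $\ell^{-n}\int e^{-\tau r}\leq C\ell^{-n/2}\eps$. The form $\int_{S^n}(|\nabla_0u|^2-nu^2)$ is coercive on spherical harmonics of degree at least two. So the choice $\phi=u$ yields $\|u\|_{H^1}\leq C\bar\eps$, that is, $\|u\|_\sharp\leq C\eps$. This proves (i).

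By \eqref{laplace} and \eqref{compare}, $\|\Delta u\|_2\leq C\eps$. The curvature of $\gamma$ is bounded, so Bochner's formula gives $\|\nabla^2u\|_2\leq C\eps$. By \eqref{hess},
$$D\leq C(|\nabla^2u|+|\nabla u|+\ell^{-2}|u|),$$
and so $\|D\|_2\leq C\eps$. Moreover $\int e^{-\sigma r}|u|\leq C\eps\|u\|_\sharp$. At a point where $r=\ur$, the triangle inequality gives $\rho\leq r(p)+\ur+o(1)$. Thus (ii) and (iii) hold with $s_0=\rho$.
\end{proof}

\begin{proof}[Proof for $n=2$]
We know that $\kappa>1$. Let $\rho'$ be a median of $s$ for the projection from $p$. By Proposition \ref{small} and Lemma \ref{trunc}, $|\Sigma|=(4\pi+o(1))\sinh^2\rho'$. By Proposition \ref{mink}, $|\Sigma|=(4\pi+o(1))\ell^2$. Hence
$$\delta:=\|\Delta s\|_*+|\rho-\rho'|+\eps\to0,\qquad\int_{S^2}u^2e^{2|u|}d\mu_0\leq C\delta^2 .$$
Moreover $\int_{S^2}e^{-2s}\leq C\ell^{-2}\leq C\eps^2$, so the right side of \eqref{quartic} is $O(\eps^2)$. Consequently
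$$\int|\kappa-c|(1-\nu_s)\leq C\eps^2,\qquad
\int_{S^2}(1-\nu_s)|\nabla_0u|\,d\mu_0=\int\frac{(1-\nu_s)|\nabla s|}{\sinh s}\leq C\eps^2.$$
The second bound uses H\"older's inequality with exponents $2,4,4$. Also
$$(\kappa-c)\nu_s\,d\mu=\ell^{-1}\sinh u\,\sinh s\,d\mu_0=\big(u+O(u^2e^{2|u|})\big)d\mu_0 .$$
Testing \eqref{laplace} therefore gives the identity in (i) with error $O(\delta^2\|\phi\|_{C^1})$. In the same way, \eqref{balance} gives $\int_{S^2}u\theta^i=O(\eps+\delta^2)$.

Let $f$ be the projection of $\operatorname{sign}u$ orthogonal to the $\theta^i$. There is a solution of $-\Delta_0\phi-2\phi=f$ with $\|\phi\|_{C^1}\leq C$. Using it as test function, together with Proposition \ref{mink}, we obtain $\|u\|_{L^1(S^2)}\leq C(\eps+\delta^2)$. On the other hand, $|\rho-\rho'|\leq C\|u\|_{L^1(S^2)}$, and by \eqref{laplace}
$$\|\Delta s\|_*\leq2\|\kappa-c\|_1+C\eps\leq C\big(\|u\|_{L^1(S^2)}+\delta^2+\eps\big).$$
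Thus $\delta\leq C(\eps+\delta^2)$, whence $\delta\leq C\eps$. This proves (i).

Now apply Lemma \ref{trunc} to $s$ with the projection from $o$, and call the median $s_0$. We get
$$\int e^{-\tau r}|\nabla s|\leq C\lambda^{1-\tau}\eps,\qquad\int e^{-\sigma r}|e^{s-s_0}-1|\leq C\lambda^{2-\sigma}\eps .$$
Both are $O(\eps^2)$. Since $D\leq C|\nabla s|+C(|A-\kappa\gamma|+|\kappa-c|)$, and the last bracket has $L^2$ norm $O(\eps)$, the integral estimate in (ii) follows.

The intrinsic disc of radius $\eps$ about $x\in\Sigma$ projects from $o$ to a set of measure at least $\eps^2e^{-2r(x)}/C$. The exponential bound of Lemma \ref{trunc} and $|\nabla s|\leq1$ therefore imply
$$|s(x)-s_0|\leq C\eps\,r(x).$$
At a point where $r=\ur$, this gives $s_0\leq r(p)+\ur+o(1)$, which completes (ii).

If $r(p)$ is bounded, then $r\leq s+C$, and so $\sup|s-s_0|\leq C\eps\ur$. Since $\rho'$ is a value of $s$, we have $\sup|u|+|s_0-\rho|\leq C\eps\ur$. Finally
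$$\|\nabla u\|_2^2\leq\|\Delta s\|_*(\|\nabla u\|_2+\|u\|_\infty)$$
gives $\|\nabla u\|_2^2\leq C\eps^2\ur=o(\lambda^{-1})$, and (iii) follows.
\end{proof}

\section{Unique approximation to coordinate spheres}\label{unique}

The assumption that the mass vector is timelike is used for the first time in the next theorem.

\begin{thm}\label{center}
We have $r(p)\to0$. In particular $\sup(|r-\rho|+|\nu-\partial_r|)\to0$. Moreover,
$$|\Sigma|_g=\omega_n\ell^n-(n\omega_nm+o(1))\,\ell .$$
\end{thm}
\begin{proof}
Let $W$ be one of the static potentials $V$ and $W^i=\theta^i\sinh s$, and let $F$ be either $\sinh$ or $\cosh$. Multiply the identity of Lemma \ref{poincare}, for $Z=\U_W$, by $F(s)^{-1}-F(s_0)^{-1}$ and integrate. By Theorem \ref{approx} (ii),
\begin{equation}\label{flux}
\int\frac{\U_W(\nu)}{F(s)}=\frac1{F(s_0)}\int_\Omega W\varrho+O(\eps^2)=\frac{\M(W)+o(e^{r(p)})}{F(s_0)}+O(\eps^2).
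\end{equation}
In the last step we used $|W|\leq e^{r(p)+r}$, the integrability of $e^r\varrho$, and $B_{\ur}\subset\Omega$.

For $W=W^i$ we have
$$\frac{WA-\nu(W)\gamma}{\sinh s}=\theta^i(A-c\nu_s\gamma)-\nu(\theta^i)\gamma=O(D).$$
So \eqref{JM} and Theorem \ref{approx} (ii) give
$$\int\frac{\U_{W^i}(\nu)}{\sinh s}=2\int\theta^i(H-n\kappa)+O(\eps^2).$$
This is $O(\eps^2)$ by Theorem \ref{approx} (i), because $\Delta_0\theta^i=-n\theta^i$. Since $\eps^2\sinh s_0\leq Ce^{r(p)}\lambda\eps^2$, \eqref{flux} shows that $\M(W^i)=o(e^{r(p)})$ for every $i$. But by \eqref{centered},
$$\Big(\sum_i\M(W^i)^2\Big)^{1/2}=2n\omega_n|m|\sinh r(p).$$
Thus $\sinh r(p)=o(e^{r(p)})$, which forces $r(p)\to0$. Theorem \ref{approx} (iii) now applies, and $\ell$ is comparable to $\lambda$.

Integrate \eqref{Phi}, and use \eqref{flux} with $W=V$ and $F=\cosh$. By Theorem \ref{approx} (iii), we may replace $s$ by $\rho$ in the second term of $\Phi$. The result is
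$$2\int(n\kappa-H)+\frac1{\ell\cosh\rho}\int\tr_\Sigma h=-\frac{2n\omega_nm}{\cosh\rho}+o(\ell^{-1}).$$
Theorem \ref{approx} (i) with $\phi=1$ gives $\int(n\kappa-H)=n\ell^{n-2}\int_{S^n}u+o(\ell^{-1})$. By \eqref{graph} and Theorem \ref{approx} (iii),
$$|\Sigma|_g=\omega_n\ell^n+n\ell^{n-1}\cosh\rho\int_{S^n}u+\frac12\int\tr_\Sigma h+o(\ell).$$
These three formulas imply the expansion of the area.
\end{proof}

\section{Existence and uniqueness of constant mean curvature foliations}\label{ex}

Let $\hat g=\ell^{-2}g|_\Sigma=g_0+k$, with measure $d\hat\mu$ and scalar curvature $\hat R$. Since $\kappa^2-1=\ell^{-2}$, the normalized Jacobi operator is
$$L=-\hat\Delta-\ell^2q=-\hat\Delta-n-P,\qquad P=\ell^2\big(|\tf_g|^2+E\big).$$
Its bilinear form is $\hat Q=\ell^{2-n}Q$.

\begin{prop}\label{jacobi}
We have $m>0$, the hypersurface $\Sigma$ is strictly stable, and $L$ is invertible. The solution of $L\phi=-n$ tends to $1$ uniformly.
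\end{prop}
\begin{proof}
Put $\eta=\ell^{(1-n)/2}$, and note that $\ell^{1-\tau}=o(\eta)$. In this proof, norms and integrals are taken on $(S^n,g_0)$ unless marked otherwise. The letter $y$ denotes a linear combination of the $\theta^i$. We have
$$k=(\ell^{-2}\sinh^2s-1)g_0+\ell^{-2}du\otimes du+\ell^{-2}h|_\Sigma .$$
Since $|A|$ is bounded, $|\nabla_0^2u|\leq C\ell^2$. Hence $|k|+|\nabla_0k|\leq C(|u|+|\nabla_0u|+\ell^{1-\tau})$, and Theorem \ref{approx} gives
\begin{equation}\label{k}
\sup|k|\to0,\qquad\|k\|_{H^1}=o(\eta).
\end{equation}

As $s\geq1$, Proposition \ref{negl} shows that $E$ itself is negligible. Thus
$$P=\dv_{\hat g}X+G,\qquad|X|\leq C\ell^{1-\tau},\qquad|G|\leq C(\ell^2D^2+\ell^{1-\tau}).$$
Since $D$ is bounded and $\int_\Sigma D^2d\mu=o(\ell^{-1})$, we have $\|\ell^2D^2\|_{L^j}=o(\ell^{2-(n+1)/j})$ for each $j\geq1$. So
\begin{equation}\label{P}
\|X\|_{L^\infty}+\|G\|_{L^{2(n+1)/(n+3)}}=o(\eta),\qquad\|G\|_{L^{(n+1)/2}}\to0 .
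\end{equation}
Let $Q_0(f,f')=\int(\langle\nabla_0f,\nabla_0f'\rangle-nff')$, and recall that $Q_0(y,\cdot)=0$. From \eqref{k}, \eqref{P}, and the embedding $H^1\subset L^{2(n+1)/(n-1)}$, we obtain
\begin{equation}\label{forms}
\begin{gathered}
|\hat Q(f,f')-Q_0(f,f')|\leq o(1)\|f\|_{H^1}\|f'\|_{H^1},\\
|\hat Q(y,f)|\leq o(\eta)\|y\|_{L^2}\|f\|_{H^1},\qquad
\Big|\int Pf\,d\hat\mu\Big|\leq o(\eta)\|f\|_{H^1}.
\end{gathered}
\end{equation}

On first harmonics we need more precision. The Gauss equation gives
$$P=-\tfrac12\big(\hat R-n(n-1)\big)+\tfrac12\ell^2\big(R+n(n+1)+|\tf_g|^2\big).$$
The second summand is $o(\eta^2)$ in $L^1$, by (H) and Theorem \ref{approx} (iii). Expand $\hat R$ in $k$ and integrate by parts. For a fixed smooth function $f$, the nonlinear terms contribute $O(\|k\|_{H^1}^2)$, and so
$$\int Pf\,d\hat\mu=-\frac12\int\big\langle k,\nabla_0^2f-(\Delta_0f+(n-1)f)g_0\big\rangle+o(\eta^2).$$
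Now use $\nabla_0^2y=-yg_0$. The choice $f=y$ gives
\begin{equation}\label{KW}
\int Py\,d\hat\mu=o(\eta^2)\|y\|_{L^2}.
\end{equation}
For $\|y\|_{L^2}=1$, the choice $f=y^2$ gives
$$\int Py^2d\hat\mu=\int\Big(-k(\nabla_0y,\nabla_0y)+\tr k\,\big(|\nabla_0y|^2-\tfrac{n-1}2y^2\big)\Big)+o(\eta^2),$$
while
$$\int\big(|dy|_{\hat g}^2-ny^2\big)d\hat\mu=\int\Big(-k(\nabla_0y,\nabla_0y)+\tfrac12\tr k\,\big(|\nabla_0y|^2-ny^2\big)\Big)+o(\eta^2).$$
Hence $\hat Q(y,y)=-\frac12\int\tr k\,(|\nabla_0y|^2+y^2)+o(\eta^2)$. The factor $|\nabla_0y|^2+y^2$ is the constant $(n+1)/\omega_n$. By Theorem \ref{center}, $\frac12\int\tr k=-n\omega_nm\eta^2+o(\eta^2)$. Therefore
\begin{equation}\label{eigen}
\hat Q(y,y)=\big(n(n+1)m+o(1)\big)\eta^2\|y\|_{L^2}^2 .
\end{equation}
By \eqref{balance}, $y$ has mean zero on $\Sigma$. So stability forces $m>0$.

Suppose that $\int f\,d\hat\mu=0$. Write $f=\bar f+y+w$, where $\bar f$ is constant and $w$ contains the harmonics of degree at least two. By \eqref{k}, $|\bar f|\leq o(\eta)\|y+w\|_{L^2}$. Then \eqref{forms} and \eqref{eigen} yield
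$$\hat Q(f,f)\geq C^{-1}\big(\eta^2\|y\|_{L^2}^2+\|w\|_{H^1}^2\big),$$
which is strict stability. Since $\hat Q$ is positive definite on a hyperplane and $\hat Q(1,1)<0$, the operator $L$ has no kernel.

Finally, $\psi=\phi-1$ solves $L\psi=P$. Write $\psi=y+w$, where $w$ is now orthogonal to the first harmonics and has $g_0$-mean $\bar w$. We have $Q_0(w,w-2\bar w)\geq\|w\|_{H^1}^2/C$. Testing the equation with $w-2\bar w$ and using \eqref{forms} gives
$$\|w\|_{H^1}\leq o(\eta)(1+\|y\|_{L^2}).$$
Testing with $y$ and using \eqref{KW} and \eqref{eigen} then gives $\|y\|_{L^2}\to0$. Thus $\|\psi\|_{L^2}\to0$. The equation for $\psi$ can be written as
$$-\hat\Delta\psi-n\psi=\dv_{\hat g}\big((1+\psi)X\big)-X(\psi)+G(1+\psi).$$
Since $(n+1)/2>n/2$, the De Giorgi--Moser estimate applies with a uniform constant. It gives
$$\sup|\psi|\leq C\big(\|\psi\|_{L^2}+\|X\|_{L^\infty}+\|G\|_{L^{(n+1)/2}}\big)\to0 .\qedhere$$
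\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
If $m<0$, Proposition \ref{jacobi} shows that no sequence as in Section \ref{prelim} exists. This is the last assertion of the theorem.

Let $m>0$. Theorem \ref{center} and Proposition \ref{jacobi} hold for every such sequence. So there is $r_2$ with the following property. If $t\in[0,1]$ and $\Sigma$ is a stable constant mean curvature hypersurface for $g^t$ enclosing $B_{r_2}$, then:
\begin{itemize}
\item its mean curvature is $n\coth\rho$ for some $\rho$, and $|r-\rho|\leq1$ on $\Sigma$;
\item it is a radial graph about $o$, with $\nu_r\geq1/2$ and $|A|\leq C$;
\item it is strictly stable, $L$ is invertible, and $L^{-1}(-n)>0$.
\end{itemize}
We take $r_2$ large, set $\rho_0=r_2+1$, and fix $\rho>\rho_0$. Let $\mathcal S$ be the set of such pairs $(t,\Sigma)$ with mean curvature $n\coth\rho$. By Schauder estimates, $\mathcal S$ is compact in the $C^{2,\alpha}$ topology of radial graphs. Strict stability and the inequality $\ur>r_2$ are open conditions. So the implicit function theorem shows that the projection $\mathcal S\to[0,1]$ is a local homeomorphism. All of its fibers therefore have the same cardinality.

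For $t=0$, the normal component of each rotation field lies in the kernel of $L$, and so vanishes. Thus $\Sigma$ is a coordinate sphere. The large coordinate spheres of $g^0$ are stable and have $\kappa^2=1+a^{-2}-2ma^{-n-1}$, which is strictly decreasing in $a=\sinh r$. So the fiber over $0$ has exactly one element. The same is then true of the fiber over $1$, whose element we call $\Sigma_\rho$.

A stable constant mean curvature hypersurface that encloses $B_{r_2+3}$ has $\rho>\rho_0$, and hence equals $\Sigma_\rho$. This proves (ii) with $r_0=r_2+3$. Part (iii) is Theorem \ref{center}.

By uniqueness and the implicit function theorem, $\Sigma_\rho$ depends smoothly on $\rho$. Its normal speed $\phi$ satisfies
$$L\phi=\ell^2\frac{d}{d\rho}(n\coth\rho)=-n,$$
and so it is positive. The radial graphs $\Sigma_\rho$ thus move outward with positive speed and tend to infinity. They foliate the complement of a compact set, which proves (i).
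\end{proof}

\end{document}
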